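\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Hofer growth of autonomous flows: a sharp dichotomy on surfaces and intermediate growth on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every surface $M$ of finite genus and finite area, the Hofer norm of an autonomous Hamiltonian flow either grows linearly or never exceeds $\frac12\Area(M)$. This was known for the sphere, with $19$ in place of $\frac12$. The constant $\frac12$ is optimal on every surface other than the sphere. On the sphere the optimal constant lies between $\frac38$ and $\frac12$. In higher dimensions the dichotomy fails: in every dimension $2m\geq4$ we construct a smooth autonomous flow on a symplectic torus whose Hofer norm grows like $\log t$.
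\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $(M,\omega)$ be a connected symplectic manifold without boundary. A compactly supported Hamiltonian $K_t$, $t\in[0,1]$, generates an isotopy through the equation $i_{X_t}\omega=-dK_t$. The time-one maps $\varphi_K$ of these isotopies form the group $\Ham(M)$. The \emph{Hofer norm} \cite{H,P-book} is
\[
|\varphi|=\inf\Big\{\int_0^1\|K_t\|\,dt\ :\ \varphi_K=\varphi\Big\}.
\]
Here $\|\cdot\|$ is the uniform norm, and $K_t$ is required to have zero mean when $M$ is closed. The metric $d(\varphi,\psi)=|\varphi^{-1}\psi|$ is bi-invariant. For a smooth, compactly supported, time-independent Hamiltonian $F$ with flow $\{f_t\}$, put
\[
\rho(F)=\lim_{t\to+\infty}\frac{|f_t|}{t}.
\]
The flow has \emph{linear growth} if $\rho(F)>0$, and \emph{intermediate growth} if $\rho(F)=0$ while $|f_t|$ is unbounded. The following question of Polterovich is recorded in \cite[Question 1.1]{BFPS}.

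\begin{question}\label{q}
Can an autonomous Hamiltonian flow have intermediate growth?
\end{question}

Polterovich and Siburg \cite{PSib} showed that it cannot on open surfaces of infinite area. Buhovsky, Feuerstein, Polterovich and Shelukhin \cite{BFPS} treated the sphere and found an \emph{enhanced dichotomy}: if $\rho(F)=0$, then $|f_t|\leq19\Area(S^2)$ for all $t$. They raised the problem of improving this constant. In \cite[Section 4.1]{BFPS} they also outlined an approach to other compact surfaces, based on \cite{MT}, and stated the expectation that an enhanced dichotomy holds there. To our knowledge a proof has not appeared.

In this paper a \emph{surface} is a connected symplectic two-manifold, closed or open, of finite genus and finite area. This includes the interior of any compact surface with boundary.

\begin{thm}[Enhanced dichotomy]\label{thm:main}
Let $M$ be a surface. If $\rho(F)=0$, then
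\[
|f_t|\leq\tfrac12\Area(M)\qquad\text{for all }t\in\R.
\]
\end{thm}

Let $C(M)$ be the smallest constant which can replace $\frac12$ for a given $M$.

\begin{thm}[Optimality]\label{thm:opt}
We have $C(M)=\frac12$ for every surface $M\neq S^2$, and $\frac38\leq C(S^2)\leq\frac12$.
\end{thm}

We do not determine $C(S^2)$. The constant $\frac12$ is optimal for the universal cover of $\Ham(S^2)$; see Remark~\ref{rem:cover}.

The bound in \cite{BFPS} is deduced from a structure theorem, which we improve as well. Let $z:S^2\to[-\frac12,\frac12]$ be the height function, and let $\widehat d$ be the metric on the Hofer completion of $\Ham(S^2)$. Every continuous function on $S^2$ generates a one-parameter subgroup of this completion. By \cite[Theorem 1.3]{BFPS}, the flow $\{f_t\}$ stays, up to conjugation, within $19\Area(S^2)$ of a unique subgroup $\{g_t\}$ in the closure of the group generated by even functions of $z$. This subgroup is the \emph{symmetrization} of $\{f_t\}$.

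\begin{thm}[Enhanced proximality]\label{thm:prox}
For every $F\in C^\infty(S^2)$ and every $t\in\R$,
\[
\inf_{\psi\in\Ham(S^2)}\widehat d(\psi f_t\psi^{-1},g_t)\leq\tfrac12\Area(S^2).
\]
\end{thm}

In higher dimensions the answer to Question~\ref{q} is positive.

\begin{thm}[Intermediate growth]\label{thm:torus}
For every $m\geq2$ there are a linear symplectic form on the torus $T^{2m}$ and a function $F\in C^\infty(T^{2m})$ whose flow satisfies
\[
\frac{\log t-2}{32}\leq|f_t|\leq2\log t+1\qquad\text{for all }t\geq1.
\]
\end{thm}

Let us describe the approach. The criterion for bounded growth is the one discovered in \cite{BFPS}: for each $a$, the twists of the flow along the level circles enclosing area $a$ must cancel. In \cite{BFPS} the circles are brought together by Sikorav's trick \cite{Sik}, one dyadic range of areas at a time, and the costs add up. Our new step handles all areas at once. We encode the discs bounded by the level circles as arcs of $\R/\Z$ and realize them as thin sectors of an annulus which almost fills $M$. We then rotate the annulus by half a turn, leaving each disc behind at the moment it reaches a standard position. The total cost is that of the half-turn and its inverse, however many discs there are. For linear growth we use the link spectral invariants of \cite{CHMSS} (compare \cite{PSh}), applied on a double cover when $M\neq S^2$.

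Two recent papers concern related questions. Polterovich and Shelukhin \cite{PSh26} show that $\Ham(S^2)$ contains elements arbitrarily far from the autonomous maps, so Theorem~\ref{thm:prox} has no analogue for general elements. Alizadeh and Shelukhin \cite{AS} study when the iterates of a map stay Hofer-separated from the identity.

\medskip\noindent
{\sc Organization of the paper:} Section~\ref{sec:symm} defines the symmetrization on an arbitrary surface and approximates it by step functions. Section~\ref{sec:growth} contains the conjugation lemma (Section~\ref{ss:conj}), the upper bounds (Section~\ref{ss:upper}), the criterion for linear growth (Section~\ref{ss:lower}) and the proof of optimality (Section~\ref{ss:opt}). Theorem~\ref{thm:torus} is proved in Section~\ref{sec:torus}. Section~\ref{sec:disc} lists what remains open.

\section{The symmetrization map}\label{sec:symm}

Rescaling $\omega$ rescales the area and the Hofer norm by the same factor. So in Sections~\ref{sec:symm} and~\ref{sec:growth} we assume that $M$ is a surface of area $1$. We put $A=\frac12$ if $M=S^2$, and $A=1$ otherwise. On closed manifolds we allow Hamiltonians of non-zero mean. For autonomous $H,H'$ and for $g,\psi\in\Ham(M)$ we have the elementary estimates
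\begin{equation}\label{eq:basic}
d(\varphi_H,\varphi_{H'})\leq2\|H-H'\|,\quad|\rho(H)-\rho(H')|\leq2\|H-H'\|,\quad d(g,\psi g\psi^{-1})\leq2|\psi|.
\end{equation}

We use two standard facts. First, $\pi_1(\Ham(M))$ is trivial for closed surfaces of positive genus and has order two for $S^2$ \cite[Section 7.2]{P-book}. Second, an open surface embeds symplectically into a closed surface of positive genus. Indeed, it embeds smoothly by \cite{Ri}. After scaling the area form of the target so that the image has area $1$, the embedding can be made symplectic by the Greene--Shiohama theorem \cite{GS}.

\subsection{Symmetrization of step functions}

A \emph{disc} is a smoothly embedded closed disc. A finite family of discs is \emph{laminar} if their boundaries are pairwise disjoint and any two of them are nested or disjoint.

\begin{lemma}\label{lem:moser}
Let $(D_i)$ and $(D_i')$ be laminar families with $\Area(D_i)=\Area(D_i')$, such that $D_i\subset D_j$ if and only if $D'_i\subset D'_j$. Then there is $\psi\in\Ham(M)$ with $\psi(D_i)=D_i'$ for all $i$.
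\end{lemma}

\begin{proof}
Apply the disc theorem to the maximal discs, and then successively inside them. This gives a diffeomorphism $\psi_1$ with $\psi_1(D_i)=D'_i$ which is isotopic to the identity with compact support. The form $\psi_1^*\omega-\omega$ has a compactly supported primitive. Its integral over each $\partial D_i$ is zero, so the primitive can be chosen to vanish on vectors tangent to these circles. Moser's isotopy then preserves each $D_i$ and corrects $\psi_1$ to a symplectomorphism. By the parametric Moser argument, this symplectomorphism is the endpoint of a symplectic isotopy. Near the moving maximal discs the isotopy has a generating Hamiltonian. Cutting it off gives $\psi$.
\end{proof}

\begin{defin}
A \emph{step function} is a function $S=c+\sum_ic_i\one_{D_i}$, where $(D_i)$ is laminar. The numbers $c_i$ are its \emph{weights}. Writing $a_i=\Area(D_i)$, its \emph{profile} is
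\[
u_S(a)=\sum_{i:\,a_i>a}c_i .
\]
A \emph{smoothing} of $S$ is obtained by choosing pairwise disjoint collars of the circles $\partial D_i$, and replacing each $\one_{D_i}$ by a smooth function with values in $[0,1]$ which equals $\one_{D_i}$ outside the $i$-th collar.
\end{defin}

We ignore the values of a step function on the circles $\partial D_i$. A smoothing differs from $S$ by at most $\max|c_i|$, and its values lie in the convex hull of the values of $S$. Its summands have commuting flows, because their differentials have disjoint supports.

\subsection{Symmetrization of smooth functions}

Call $F\in C_c^\infty(M)$ \emph{inessential} if every component of every regular level set is a contractible circle. On the sphere every function is inessential. Each such component $C$ bounds a disc $D_C$, which is unique if $M\neq S^2$. On the sphere we take the smaller of the two discs. At most one component bisects the area of the sphere, and we treat its level as a critical one. Thus $\Area(D_C)<A$ in all cases.

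Two discs with disjoint boundaries are nested, or disjoint, or together cover $M$. The last case forces $M=S^2$, where it is excluded by the area bound. Hence every finite family of discs $D_C$ is laminar.

Put $\sigma(C)=1$ if $F$ increases as one enters $D_C$, and $\sigma(C)=-1$ otherwise. Let $\nu(s)$ be the number of components of the regular level $F^{-1}(s)$. As observed in \cite{BFPS},
\begin{equation}\label{eq:banach}
\int_\R\nu(s)\,ds<\infty .
\end{equation}
Indeed, the periods $T(C)$ of the non-constant closed orbits of the flow are bounded below by a positive constant \cite{Y}. On the other hand, $\int\sum_{C\subset F^{-1}(s)}T(C)\,ds$ is the area covered by the regular levels, which is at most $1$.

\begin{defin}
The \emph{profile} of an inessential function $F$ is
\[
u_F(a)=\int_\R\ \sum_{\substack{C\subset F^{-1}(s)\\ \Area(D_C)>a}}\sigma(C)\,ds,\qquad a\in[0,A].
\]
\end{defin}

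Clearly $u_F(A)=0$ and $u_{tF}=t\,u_F$ for $t\in\R$. We shall see in Section~\ref{ss:upper} that on the sphere the function $\frac12u_F(\frac12-|z|)$ generates the symmetrization of \cite{BFPS}.

\begin{lemma}\label{lem:approx}
Let $F$ be inessential. Then $u_F$ is continuous. For every $\eps>0$ there is a step function $S=c+\sum c_i\one_{D_i}$ with all $a_i<A$ and
\[
|c_i|\leq\eps,\qquad\|F-S\|\leq\eps,\qquad\|u_F-u_S\|\leq\eps .
\]
If $M$ is open, then also $|c|\leq\eps$.
\end{lemma}

\begin{proof}
By \eqref{eq:banach} and Sard's theorem, there is a finite union $J\subset[\min F,\max F]$ of disjoint closed intervals of regular values such that the integral of $\nu$ over the complement of $J$ is less than $\eps/2$. Since $\nu\geq1$ on the range of $F$, the set $[\min F,\max F]\setminus J$ has measure less than $\eps/2$.

The set $F^{-1}(J)$ consists of finitely many annuli, say $n$. Along each of them $\sigma(C)$ is constant, and $\Area(D_C)$ is a continuous, strictly monotone function of the level. Hence the part of the integral defining $u_F(a)$ which is taken over $J$ is continuous in $a$. It is within $\eps/2$ of $u_F$. As $\eps$ is arbitrary, $u_F$ is continuous.

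Divide $J$ into intervals $J_j$ of length $|J_j|\leq\delta$, choose interior points $s_j\in J_j$, and put
\[
S=\min F+\sum_j|J_j|\,\one_{\{F>s_j\}} .
\]
The function $\one_{\{F>s_j\}}-\sum_{C\subset F^{-1}(s_j)}\sigma(C)\one_{D_C}$ has no jumps, so it is constant. Thus $S$ is a step function with weights $\pm|J_j|$, and $\|F-S\|\leq\eps/2+\delta$.

The number $u_S(a)$ is a Riemann sum for the integral over $J$. Each annulus contributes to the integrand a function with values $0,\pm1$ and at most one jump. So $\|u_F-u_S\|\leq\eps/2+n\delta$, and it remains to take $\delta$ small. If $M$ is open, then $F=0$ and $S=c$ outside a compact set, which gives $|c|\leq\eps$.
\end{proof}

\section{Hofer growth of subgroups}\label{sec:growth}

\subsection{Enhanced dichotomy}

Theorem~\ref{thm:main} is contained in the following statement.

\begin{thm}\label{thm:equiv}
For $F\in C_c^\infty(M)$ the following are equivalent:
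\begin{enumerate}
\item[(i)] $\rho(F)=0$;
\item[(ii)] $F$ is inessential and $u_F\equiv0$;
\item[(iii)] $|f_t|\leq\frac12$ for all $t\in\R$.
\end{enumerate}
\end{thm}

The implication (iii)$\Rightarrow$(i) is trivial. We prove (ii)$\Rightarrow$(iii) in Section~\ref{ss:upper}, and (i)$\Rightarrow$(ii) in Section~\ref{ss:lower}.

\subsection{The conjugation lemma}\label{ss:conj}

We start with a telescoping estimate, of the kind which underlies Sikorav's trick.

\begin{lemma}\label{lem:tele}
Let $h_1,\dots,h_n$ and $\tau_1,\dots,\tau_n$ belong to $\Ham(M)$, and let $\tau_0=\tau_{n+1}$ be the identity. Then
\[
d\Big(\prod_{i=1}^n\tau_ih_i\tau_i^{-1},\ \prod_{i=1}^nh_i\Big)\leq\sum_{i=0}^nd(\tau_i,\tau_{i+1}).
\]
\end{lemma}

\begin{proof}
The first product equals
$(\tau_0^{-1}\tau_1)\,h_1\,(\tau_1^{-1}\tau_2)\,h_2\cdots h_n\,(\tau_n^{-1}\tau_{n+1})$.
By bi-invariance, deleting a bracket moves the product by the norm of that bracket.
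\end{proof}

\begin{lemma}[Conjugation lemma]\label{lem:conj}
Let $S=\sum_{i=1}^nc_i\one_{D_i}$ be a step function with all $a_i<\frac12$. Let $\alpha_1<\dots<\alpha_r$ be the distinct values among the $a_i$, and let $w_l=\sum_{a_i=\alpha_l}c_i$. Then there are discs $Q_l$ and $Q_l'$ of area $\alpha_l$, forming two disjoint nested chains, a smoothing $G$ of $S$, a smoothing $V$ of
\[
\sum_{l=1}^r\frac{w_l}{2}\big(\one_{Q_l}+\one_{Q_l'}\big),
\]
and $\psi\in\Ham(M)$, such that
\[
d(\psi\varphi_G\psi^{-1},\varphi_V)\leq\tfrac12 .
\]
In particular $\|V\|\leq\frac12\|u_S\|$.
\end{lemma}

\begin{proof}
\emph{Step 1: arcs.} The maximal discs of the family have total area less than $1$. The maximal discs properly contained in $D_i$ have total area less than $a_i$. So we can choose, by induction starting from the maximal discs, closed arcs $I_i\subset\R/\Z$ of length $a_i$ such that
\[
D_i\subsetneq D_j\ \Rightarrow\ I_i\subset\Int I_j,\qquad D_i\cap D_j=\emptyset\ \Rightarrow\ I_i\cap I_j=\emptyset.
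\]
Let $x_i$ be the midpoint of $I_i$, and define $l(i)$ by $a_i=\alpha_{l(i)}$. Choose $\kappa>0$ so small that the $2n$ endpoints of the arcs are more than $2\kappa$ apart, and
\[
\alpha_1>2\kappa,\qquad\alpha_{l+1}-\alpha_l>4\kappa,\qquad\alpha_r+2\kappa<\tfrac12 .
\]

\emph{Step 2: the rotation.} Fix numbers $\frac12-\kappa<y_1<\dots<y_{r+1}<y_*<\frac12$. The surface $M$ contains discs of any area less than $1$. Hence it contains a copy of the annulus $[-y_*,y_*]\times\R/\Z$ with the form $dy\wedge d\theta$. Let $\mathbb A$ be the subannulus $\{|y|\leq y_{r+1}\}$.

Let $Y$ be an odd function of $y$, supported in $\{|y|<y_*\}$, with $Y=y$ on $\mathbb A$ and $|Y|\leq\frac12$. Extend it by zero to $M$; it has zero mean. Its flow $R_x$ acts on $\mathbb A$ by $\theta\mapsto\theta+x$, and
\begin{equation}\label{eq:rot}
d(R_x,R_{x'})\leq\tfrac12|x-x'| .
\end{equation}
If a function $H$ is supported in $\mathbb A$, then $H\circ R_{-x}$ depends only on $x$ modulo $1$. We write $H'=H\circ R_{-1/2}$.

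\emph{Step 3: model discs.} Choose discs $Q_l\subset\mathbb A$ of area $\alpha_l$ with
\[
[-y_l,y_l]\times\big[-\tfrac{\alpha_l}2+\kappa,\tfrac{\alpha_l}2-\kappa\big]\subset\Int Q_l,\qquad
Q_l\subset(-y_{l+1},y_{l+1})\times\big(-\tfrac{\alpha_l}2-\kappa,\tfrac{\alpha_l}2+\kappa\big).
\]
This is possible because the inner rectangle has area less than $\alpha_l$, while the outer one has area greater than $(1-2\kappa)(\alpha_l+2\kappa)>\alpha_l$. Put $Q_l'=R_{1/2}(Q_l)$. By the choice of $\kappa$ we have $Q_l\subset\Int Q_{l+1}$ and $Q_r\cap Q_r'=\emptyset$.

The discs $R_{x_i}(Q_{l(i)})$ form a laminar family with the same inclusions as $(D_i)$. Indeed, if $I_i\cap I_j=\emptyset$, then the $\kappa$-neighbourhoods of these arcs are disjoint. If $I_i\subset\Int I_j$, then $l(i)<l(j)$, and the rotated outer rectangle of the $i$-th disc lies in the rotated inner rectangle of the $j$-th disc. By Lemma~\ref{lem:moser} there is $\psi\in\Ham(M)$ with $\psi(D_i)=R_{x_i}(Q_{l(i)})$ for all $i$.

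Let $\chi_l$ be a smoothing of $\one_{Q_l}$ supported in $\mathbb A$. Put
\[
H_i=c_i\,\chi_{l(i)}\circ R_{-x_i},\qquad G=\sum_iH_i\circ\psi,\qquad U=\sum_ic_i\chi_{l(i)},\qquad V=\tfrac12(U+U').
\]
If the collars are thin enough, then $G$ and $V$ are smoothings of the required step functions. In particular the maps $h_i=\varphi_{H_i}$ commute with one another, and so do the flows of all the functions $\chi_l,\chi_l'$. We have $\psi\varphi_G\psi^{-1}=h_1\cdots h_n$, in any order.

\emph{Step 4: half a turn.} Let $s_i\in[0,\frac12)$ be such that $x_i+s_i\in\{0,\frac12\}$ modulo $1$. Renumber the discs so that $s_1\leq\dots\leq s_n$. The map $R_{s_i}h_iR_{-s_i}$ is generated by $c_i\chi_{l(i)}$ or by $c_i\chi'_{l(i)}$. Therefore
\[
\prod_{i=1}^nR_{s_i}h_iR_{-s_i}=\varphi_{U_0+U_1'},
\]
where $U_0$ and $U_1$ are linear combinations of the $\chi_l$ with $U_0+U_1=U$. Put $W=\frac12(U_0-U_1)$. Then $U_0+U_1'+W'-W=V$, and so
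\[
\Big(\prod_{i=1}^nR_{s_i}h_iR_{-s_i}\Big)\cdot R_{1/2}\varphi_WR_{-1/2}\cdot\varphi_W^{-1}=\varphi_V .
\]
Apply Lemma~\ref{lem:tele} to the elements $h_1,\dots,h_n,\varphi_W,\varphi_W^{-1}$ and the conjugators $R_{s_1},\dots,R_{s_n}$, $R_{1/2}$, $R_0$. The rotation parameter increases from $0$ to $\frac12$ and then returns to $0$. By \eqref{eq:rot},
\[
d(\varphi_V,h_1\cdots h_n)\leq\tfrac14+\tfrac14=\tfrac12 .
\]
Finally, the step function smoothed by $V$ takes only values of $\frac12u_S$. This gives the bound on $\|V\|$.
\end{proof}

\subsection{Bounded growth and enhanced proximality}\label{ss:upper}

\begin{proof}[Proof of (ii)$\Rightarrow$(iii) in Theorem~\ref{thm:equiv}]
Since $u_{tF}=tu_F$, it suffices to treat $t=1$. Take $S$ from Lemma~\ref{lem:approx}, so that $\|u_S\|\leq\eps$. Write $S=c+S_1+S_2$, where $S_1$ collects the discs of area less than $\frac12$, and $S_2$ collects the others.

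No two discs of $S_2$ are disjoint, so they form a chain. Hence every value of $S_2$, and every value of $u_{S_2}$, is a value of $u_S$. It follows that $\|S_2\|\leq\eps$ and $\|u_{S_1}\|\leq2\eps$.

Apply Lemma~\ref{lem:conj} to $S_1$. We get $\|F-c-G\|\leq3\eps$ and $\|V\|\leq\eps$. The constant $c$ does not affect the flow if $M$ is closed, and $|c|\leq\eps$ if $M$ is open. By \eqref{eq:basic},
\[
|\varphi_F|\leq8\eps+|\varphi_G|\leq8\eps+\tfrac12+|\varphi_V|\leq\tfrac12+10\eps .
\]
Now let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prox}]
Let $\{g_t\}$ be generated by the continuous even function $v(z)=\frac12u_F(\frac12-|z|)$. We prove the inequality for this subgroup. By the uniqueness statement of \cite{BFPS} quoted in the introduction, it is then the symmetrization. Again it suffices to treat $t=1$.

Take $S$ from Lemma~\ref{lem:approx}. All its discs have area less than $\frac12$, so Lemma~\ref{lem:conj} applies to $S-c$. We have $\|F-c-G\|\leq2\eps$.

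By Lemma~\ref{lem:moser}, some $\vartheta\in\Ham(S^2)$ maps each $Q_l$ to $\{z\geq\frac12-\alpha_l\}$ and each $Q_l'$ to $\{z\leq\alpha_l-\frac12\}$. Then $V\circ\vartheta^{-1}$ is a smoothing of $\frac12u_S(\frac12-|z|)$. The numbers $|w_l|$ are the jumps of $u_S$. They are at most $2\eps$, because $u_S$ is within $\eps$ of a continuous function. Hence $\|V\circ\vartheta^{-1}-v\|\leq2\eps$. By \eqref{eq:basic},
\[
\widehat d\big(\vartheta\psi\,\varphi_F\,(\vartheta\psi)^{-1},g_1\big)\leq4\eps+\tfrac12+4\eps .\qedhere
\]
\end{proof}

\subsection{Linear growth}\label{ss:lower}

We first recall the classical use of the energy-capacity inequality on the universal cover (see \cite{LM} and \cite[Section 7.2]{P-book}). We state it so that it also applies in Section~\ref{sec:torus}.

\begin{lemma}\label{lem:lift}
Let $M$ be a surface other than $S^2$, in which case put $m=1$, or the quotient of the standard $\R^{2m}$ by a lattice. Let $\widetilde f_t$ be the flow of the lift of $F$ to the universal cover. Suppose that $\widetilde f_t$ displaces a symplectically embedded, relatively compact product of $m$ open rectangles, each of area at least $E$. Then $|f_t|\geq E/2$.
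\end{lemma}

\begin{proof}
Let $K$ generate $f_t$. The lift of its isotopy ends at a lift of $f_t$, and we claim that this lift is $\widetilde f_t$. For closed surfaces this holds since $\pi_1(\Ham(M))$ is trivial. For open surfaces, both isotopies fix the points outside a compact set. On a torus, every Hamiltonian vector field has zero average. So both lifts have zero average displacement, and they cannot differ by a non-zero lattice vector.

Multiply the lift of $K$ by a cut-off function equal to $1$ on the trajectory of the displaced set. We obtain a compactly supported Hamiltonian which displaces this set and has oscillation at most $2\|K_\tau\|$ at each time $\tau$. We may regard it as defined on $\R^{2m}$; for a surface, its support lies in a disc, which embeds symplectically into $\R^2$. The displaced set contains a symplectic ball of capacity $E$. By Hofer's energy-capacity inequality \cite{H}, \cite[Chapter 5]{HZ}, displacing such a ball requires total oscillation at least $E$.
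\end{proof}

\begin{cor@none}\end{cor@none}
\begin{prop}\label{prop:ess}
If $F$ is not inessential, then $\rho(F)>0$.
\end{prop}

\begin{proof}
Near a non-contractible regular level component there are action-angle coordinates $(I,\theta)\in[0,b]\times\R/\Z$ in which $F=h(I)$ and $|h'|\geq c>0$. This annulus lifts to a strip $[0,b]\times\R$. There $\widetilde f_t$ displaces the rectangle $(0,b)\times(0,ct)$. Thus $|f_t|\geq bct/2$.
\end{proof}

Next we recall the link spectral invariants. Let $N$ be a closed symplectic surface. Let $L=L_1\cup\dots\cup L_q$ be a union of disjoint circles such that the closures of the components of $N\setminus L$ are planar. Let $A_j$ and $n_j$ be the area and the number of boundary circles of the $j$-th component. The link $L$ is \emph{monotone} if, for some $\eta\geq0$, the number $A_j+2\eta(n_j-1)$ does not depend on $j$.

By \cite[Theorem 1.13]{CHMSS}, a monotone link has a spectral invariant $c_L$ with the following properties. For mean-zero $K$, the number $c_L(K)$ depends only on the element of the universal cover of $\Ham(N)$ generated by $K$. Moreover,
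\[
\frac1q\sum_{j}\int_0^1\min_{L_j}K_t\,dt\leq c_L(K)\leq\frac1q\sum_j\int_0^1\max_{L_j}K_t\,dt .
\]
It follows that every $H\in C^\infty(N)$, with mean $\langle H\rangle$, satisfies
\begin{equation}\label{eq:link}
\frac1q\sum_j\min_{L_j}H-\rho(H)\ \leq\ \langle H\rangle\ \leq\ \frac1q\sum_j\max_{L_j}H+\rho(H).
\end{equation}
To see this, assume $\langle H\rangle=0$, and let a mean-zero $K$ generate $\varphi_{tH}$. Since $\pi_1(\Ham(N))$ has order at most two, the isotopy of $K$ run twice is homotopic to that of $2tH$. Hence
\[
\frac{2t}{q}\sum_j\min_{L_j}H\leq c_L(2tH)\leq2\int_0^1\|K_\tau\|\,d\tau .
\]
Taking the infimum over $K$ and letting $t\to\infty$ gives the left inequality in \eqref{eq:link}. Replacing $H$ by $-H$ gives the right one.

\begin{prop}\label{prop:lin}
If $F$ is inessential and $u_F\not\equiv0$, then $\rho(F)>0$.
\end{prop}

\begin{proof}
\emph{Step 1: passing to a double cover.} If $M=S^2$, put $N=M$, $\widetilde F=F$ and $u=u_F$. Otherwise let $M'$ be a closed surface of positive genus containing $M$, and let $N\to M'$ be a connected double cover. Let $\widetilde F$ be the lift of $F$, extended by zero, and let $u=2u_F$, also extended by zero. Lifting isotopies and subtracting means gives $\rho(\widetilde F)\leq2\rho(F)$. So it suffices to show that $\rho(\widetilde F)>0$.

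Write $\Area(N)=2B$, so that $B\geq A$. In the case of a cover, each disc lifts to two discs of the same area. Thus Lemma~\ref{lem:approx} provides, for every $\eps>0$, a step function $S=c+\sum c_i\one_{D_i}$ on $N$ with
\[
a_i<B,\qquad|c_i|\leq\eps,\qquad\|\widetilde F-S\|\leq\eps,\qquad\|u-u_S\|\leq\eps .
\]

Let $a_*=\sup\{a:u(a)\neq0\}\in(0,B]$ and $k=\lfloor B/a_*\rfloor\geq1$. Since $u$ is continuous and $u(B)=0$, we can fix $a<a_*$ with $u(a)\neq0$ and $(k+1)a>B$. Note that $ka<B$. Let $g$ be the genus of $N$. Fix a union $\Gamma$ of $g+1$ circles which cuts $N$ into two planar halves $N_\pm$, each of area $B$. All these choices are independent of $\eps$.

\emph{Step 2: a radial model.} Choose a symplectically embedded round disc $E\subset\Int N_+$ whose area exceeds $a$ and all the $a_i$, and also exceeds $a_*$ if $k\geq2$. Let $\alpha$ be the function on $E$ giving the area of the concentric disc through a point. By Lemma~\ref{lem:moser} there are $\vartheta,\psi_i\in\Ham(N)$ with $\vartheta(E)\subset\Int N_-$ and $\psi_i(D_i)=\{\alpha\leq a_i\}$.

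Let $\chi_i$ be a smoothing of $\one_{\{\alpha\leq a_i\}}$ which is a function of $\alpha$ supported in $\Int E$. We take $\chi_i=\chi_j$ when $a_i=a_j$. Put
\[
G=c+\sum_ic_i\,\chi_i\circ\psi_i,\qquad U=\sum_ic_i\chi_i,\qquad V=\tfrac12\big(U+U\circ\vartheta^{-1}\big).
\]
For thin collars, $G$ is a smoothing of $S$. Also $|U-u(\alpha)|\leq3\eps$ on $E$, because the jumps of $u_S$ are at most $2\eps$.

The map $\varphi_{tG}$ is the product of the commuting maps generated by $\frac t2c_i\chi_i\circ\psi_i$, each taken twice. Conjugating the two copies by $\psi_i$ and by $\vartheta\psi_i$ turns this product into $\varphi_{tV}$. By \eqref{eq:basic}, the distance $d(\varphi_{tG},\varphi_{tV})$ is bounded in $t$. Hence
\[
\rho(V)=\rho(G)\leq\rho(\widetilde F)+4\eps .
\]

\emph{Step 3: two links.} The link $\Gamma$ is monotone and $V$ vanishes on it. So \eqref{eq:link} gives $|\langle V\rangle|\leq\rho(V)$.

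If $k\geq2$, then $a_*+(k-1)a<ka_*\leq B$. So we can choose $k-1$ disjoint discs of area $a$ in each of $\Int N_+\setminus\{\alpha\leq a_*\}$ and $\Int N_-\setminus\vartheta(\{\alpha\leq a_*\})$. On these discs $|V|\leq\frac32\eps$. Let $L$ consist of their boundaries, the circle $\{\alpha=a\}$, its image under $\vartheta$, and $\Gamma$. If $k=1$ there are no additional discs.

The link $L$ has $q=2k+g+1$ components. Its complement consists of $2k$ discs of area $a$, and two planar domains, each of area $B-ka$ and with $k+g+1$ boundary circles. It is therefore monotone, with
\[
\eta=\frac{(k+1)a-B}{2(k+g)}>0 .
\]
On $\{\alpha=a\}$ and on its image, $V$ equals $\frac12U(a)$. Now \eqref{eq:link} gives
\[
|U(a)|\leq q\big(\rho(V)+|\langle V\rangle|\big)+3(k-1)\eps\leq2q\,\rho(V)+3(k-1)\eps .
\]
Letting $\eps\to0$, we get $0<|u(a)|\leq2q\,\rho(\widetilde F)$.
\end{proof}

Propositions~\ref{prop:ess} and~\ref{prop:lin} give (i)$\Rightarrow$(ii). This completes the proof of Theorems~\ref{thm:equiv} and~\ref{thm:main}.

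\subsection{Optimality}\label{ss:opt}

Consider a round disc of area $a$ with area coordinate $\alpha$, and let $0<h<a$. A \emph{slow bump of height $h$} is a smooth non-increasing function $b(\alpha)$ which equals $h$ near $0$, vanishes near $a$, and satisfies $-1<b'<0$ wherever $0<b<h$. We extend it by zero. Its non-constant orbits have period $1/|b'|>1$, and its Hessian vanishes at every critical point.

\begin{proof}[Proof of Theorem~\ref{thm:opt} for $M\neq S^2$]
Let $h<a<\frac12$. Put $F=b_1-b_2$, where $b_1,b_2$ are copies of a slow bump of height $h$ on two disjoint round discs of area $a$. The contributions of the levels $s$ and $-s$ to $u_F$ cancel. So $u_F\equiv0$ and $\rho(F)=0$.

We use a theorem of McDuff and Slimowitz \cite{MS}; see also \cite{LM} for surfaces. Suppose that an autonomous flow on a closed manifold, and its linearizations at the critical points, have no non-constant closed orbits of period less than $1$. Then the path $\{f_t\}_{t\in[0,1]}$ minimizes $\int(\max K_t-\min K_t)\,dt$ in its homotopy class with fixed endpoints.

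Apply this on a closed surface $M'\supset M$ of positive genus. There all paths with the same endpoints are homotopic. So every $K$ generating $f_1$ satisfies $2\int\|K_t\|\,dt\geq2h$, that is, $|f_1|\geq h$. Now let $h\to\frac12$.
\end{proof}

\begin{rem}\label{rem:cover}
Sections~\ref{ss:conj} and~\ref{ss:upper} apply without change to the Hofer pseudo-norm on the universal cover of $\Ham(S^2)$. The example above shows that $\frac12$ is optimal there too. It also shows that if the Hofer norm is defined using $\max K_t-\min K_t$, then the optimal bound for $M\neq S^2$ is exactly $\Area(M)$.
\end{rem}

On the sphere there are two homotopy classes of paths to each map, and we must bound both. We need the following facts.
\begin{enumerate}
\item[(a)] If a mean-zero $K$ generates a non-contractible loop, then $\int_0^1\max K_t\,dt\geq\frac12$ \cite[Chapter 9]{P-book}.
\item[(b)] The spectral invariant $c(K)$ of the fundamental class \cite{Oh} is continuous in the uniform norm, and $c(K)\leq\int_0^1\max K_t\,dt$. For mean-zero $K$ it depends only on the homotopy class of the path. It equals $\max K$ if $K$ is autonomous and $C^2$-small.
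\item[(c)] The number $c(K)$ is the action of a capped $1$-periodic orbit with mean index in $[0,2]$ \cite{GG}.
\end{enumerate}
The conventions in (c) are as follows. For $K=h(z)$, an orbit with $h'(z)=j\in\Z$, capped by the $j$-fold northern cap, has action $h(z)+j(\frac12-z)$ and mean index $2j$. Recapping changes the pair (action, mean index) by an integer multiple of $(1,4)$. Hence, for any capping of such an orbit, the mean index $\Delta$ is even and
\begin{equation}\label{eq:action}
\text{action}=h(z)-zh'(z)+\Delta/4 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:opt} for $M=S^2$]
Fix $0<\eps<\frac18$. Let $h(z)$ be a smooth odd function which is concave for $z\geq0$, equals $\frac18$ for $z\geq\eps/2$, and has $h'>0$ on $(-\eps/2,\eps/2)$. Then $|h-zh'|\leq\frac18$. In the cap $\{z>\eps/2\}$ choose two disjoint round discs of area $\frac14-\frac\eps2$. On them take copies $b_1,b_2$ of a slow bump of height $\frac14-\eps$. Put
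\[
F=h(z)+b_1-b_2 .
\]
Then $F$ has zero mean, $\max F=\frac38-\eps$ and $\min F=-\frac18$. The contributions to $u_F$ of the circles $\{z=s\}$ and $\{z=-s\}$ cancel, and so do those of the two bumps. Hence $\rho(F)=0$.

We claim that $c(F)=\max F$. Let $0<t\leq1$, and consider the capped $1$-periodic orbits of $tF$ with mean index in $[0,2]$. At a critical point the Hessian vanishes, so the capping is trivial. The action is then either $t\max F$ or at most $t/8$. The non-constant orbits lie in $\{|z|<\eps/2\}$. By \eqref{eq:action}, their actions are at most $t/8$ or at least $\frac38$. Thus
\[
c(tF)\in\big(-\infty,\tfrac t8\big]\cup\{t\max F\}\cup\big[\tfrac38,\infty\big),\qquad\text{where }\tfrac t8<t\max F<\tfrac38 .
\]
The middle value is taken for small $t$. By continuity it is taken for all $t\leq1$, which proves the claim.

Now let a mean-zero $K$ generate $f_1$. If its path is homotopic to $\{f_t\}_{t\in[0,1]}$, then $\int\max K_t\,dt\geq c(F)=\frac38-\eps$. Otherwise $(K_t-F)\circ f_t$ generates a non-contractible loop, and (a) gives $\int\max K_t\,dt\geq\frac12+\min F=\frac38$. Hence $|f_1|\geq\frac38-\eps$.
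\end{proof}

\section{Intermediate growth in higher dimensions}\label{sec:torus}

We use an irrational torus, of the kind which appears in Zehnder's example of hypersurfaces without closed characteristics \cite{Z}. An arbitrarily long, thin box embeds along an irrational direction. This produces flows of bounded growth whose bounds are arbitrarily large. We then add infinitely many of them, with disjoint supports.

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $m=2$. Give $\R^4$ the form $dx\wedge dy+dp\wedge dq$. Let $M$ be its quotient by the lattice generated by $e_y$, $e_p$, $e_q$ and $e_x+\sqrt2\,e_p$. Thus $y$ and $q$ are defined modulo $1$, and $(x,p)$ ranges over the torus $\mathbb T=\R^2/\langle(0,1),(1,\sqrt2)\rangle$.

\emph{Step 1: the Hamiltonian.} For $n\geq1$ put
\[
\ell_n=\frac1{10n^2},\qquad L_n=10n^3,\qquad\delta_n=\frac1{20L_n}.
\]
Since $\sum2\ell_n<1$, there are pairwise disjoint arcs $J_n=[y_n-\ell_n,y_n+\ell_n]$ in $\R/\Z$.

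The rectangle $[0,2L_n]\times[-\delta_n,\delta_n]$ injects into $\mathbb T$. Indeed, let $1\leq k\leq2L_n$, and let $j$ be the integer nearest to $k\sqrt2$. Then
\[
|k\sqrt2-j|=\frac{|2k^2-j^2|}{k\sqrt2+j}\geq\frac1{4k}\geq\frac1{8L_n}>2\delta_n .
\]

Fix a smooth function $b:\R\to[0,1]$ supported in $(0,1)$ and equal to $1$ on $[\frac14,\frac34]$. Fix also a smooth odd function $\beta:\R\to[-1,1]$ supported in $(-1,1)$, with $\beta(s)=s$ for $|s|\leq\frac12$. On the embedded set $\{0\leq x\leq2L_n,\ |p|\leq\delta_n,\ y\in J_n\}$ define
\[
K_n=e^{-n}\,b\Big(\frac{x}{L_n}\Big)\,b\Big(\frac{2(y-y_n)}{\ell_n}\Big)\,\beta\Big(\frac p{\delta_n}\Big),
\]
and extend it by zero to $M$.

Let $\tau_n$ be the time-one map of the Hamiltonian $-n\beta\big((y-y_n)/\ell_n\big)$, which is supported in $\{y\in J_n\}$ and has zero mean. On $\{|y-y_n|\leq\ell_n/2\}$ the map $\tau_n$ is the translation of $x$ by $n/\ell_n=L_n$. So $K_n$ and $K_n\circ\tau_n^{-1}$ have disjoint supports, both contained in $\{y\in J_n\}$. Put
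\[
F=\sum_{n\geq1}F_n,\qquad F_n=K_n-K_n\circ\tau_n^{-1}.
\]
The $C^r$-norm of $F_n$ is $O(e^{-n}n^{3r})$ for each $r$, so $F$ is smooth. The $F_n$ have zero mean and disjoint supports, and $\|F_n\|\leq e^{-n}$.

\emph{Step 2: the upper bound.} Let $t\geq1$ and $n_0=\lfloor\log t\rfloor$. Put $K=\sum_{n\leq n_0}K_n$ and $\tau=\prod_{n\leq n_0}\tau_n$. The Hamiltonians of the $\tau_n$ have disjoint supports, so $|\tau|\leq n_0$. We have
\[
f_t=\big(\varphi_{tK}\,\tau\,\varphi_{tK}^{-1}\,\tau^{-1}\big)\cdot\varphi_{tF_{>}},\qquad F_>=\sum_{n>n_0}F_n .
\]
Hence $|f_t|\leq2n_0+te^{-(n_0+1)}\leq2\log t+1$.

\emph{Step 3: the lower bound.} Let $n\geq1$, and consider the region of $\R^4$ given by
\[
\frac{L_n}4<x<\frac{3L_n}4,\qquad\frac{\ell_n}8<y-y_n<\frac{3\ell_n}8,\qquad|p|<\frac{\delta_n}2 .
\]
There the lift of $F$ equals $e^{-n}p/\delta_n$. So $\widetilde f_t$ fixes $x,y,p$ and translates $q$ by $te^{-n}/\delta_n$. It therefore displaces the part of the region where $0<q<te^{-n}/\delta_n$. This part is a product of two rectangles, of areas $L_n\ell_n/8=n/8$ and $te^{-n}$. By Lemma~\ref{lem:lift},
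\[
|f_t|\geq\tfrac12\min\big(n/8,\ te^{-n}\big).
\]
For $t\geq e^2$ take $n=\lfloor\frac12\log t\rfloor$. Then $te^{-n}\geq e^n\geq n/8$, so $|f_t|\geq n/16\geq(\log t-2)/32$. For $t<e^2$ the required bound is trivial.

For $m>2$, take the product with a standard torus $T^{2m-4}$ and pull back $F$. Step 2 is unchanged. In Step 3, multiply the displaced set by $m-2$ large rectangles.
\end{proof}

\section{Discussion}\label{sec:disc}

\subsection{Surfaces}

Two questions remain in dimension two. The first is the exact value of $C(S^2)\in[\frac38,\frac12]$. The example of Section~\ref{ss:opt} which gives $\frac12$ on other surfaces only controls one of the two homotopy classes of paths on the sphere.

The second concerns infinite genus. Together with \cite{PSib}, Theorem~\ref{thm:main} answers Question~\ref{q} for all connected symplectic two-manifolds except those of finite area and infinite genus. Our lower bound does not reach this case, because the number $q$ in the proof of Proposition~\ref{prop:lin} grows with the genus.

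\subsection{Higher dimensions}

The proof of Theorem~\ref{thm:torus} uses the irrationality of $[\omega]$ in an essential way.

\begin{question}
Is there a flow of intermediate growth on a closed symplectic manifold with rational symplectic class, for instance on the standard $T^4$ or on $\mathbb{C}P^2$?
\end{question}

\end{document}
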